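\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\C}{\mathscr C}
\newcommand{\Pol}{\mathscr P}
\newcommand{\U}{\mathscr U}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[Galois orbits of newforms]{On the Galois orbits of newforms of level exactly divisible by 8}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Maeda's conjecture and its generalizations predict that the newforms of a fixed level fall into boundedly many Galois orbits in each weight. For every level exactly divisible by $8$, we show that there are only $O(\log k)$ orbits for infinitely many weights $k$. The proof is $2$-adic, and works by computing slopes of the parameter that replaces $a_2$ at these levels.
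\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Background}
An algebraic number whose $p$-adic valuation has a large denominator has large degree, so one might hope to use slopes to show that Hecke fields are large. When $p$ does not divide the level, the evidence points the other way. The conjecture of Breuil, Buzzard, and Emerton asserts that in even weight the slope is an integer whenever the local reduction is reducible. Arsovski~\cite{Ars} treats slopes below $\frac{p-1}2$, and Liu, Truong, Xiao, and Zhao~\cite{LTXZ} treat all slopes for $p\ge 11$ and very generic reductions. Using~\cite{LTXZ}, Bao, Bergdall, and Levin~\cite{BBL} show that in the non-split case the number of components of the crystalline deformation space grows linearly with the weight. Thus Hecke algebras tend to have very many $p$-adic factors. Over $\QQ$ the opposite is expected. The following is a weak form of Maeda's conjecture~\cite{HM} and of its extension to all levels~\cite{Tsa,DPT}.

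\begin{conjecture}\label{conj}
The number of Galois orbits of newforms of a fixed level is bounded independently of the weight.
\end{conjecture}

In weight $k$ the trivial bound is $O(k)$. There is a substantial literature on the growth of Hecke fields with the level (see~\cite{Ser,BPR,SZ}). It relies on there being few algebraic integers of bounded degree that satisfy the Ramanujan bound, and this fails when the weight grows.

We show that at the prime $2$, and at every level exactly divisible by $8$, there are infinitely many weights in which the Hecke algebra has very few $2$-adic factors. In these weights we get conjecture~\ref{conj} up to a logarithm.

\begin{theorem}\label{main}
Let $N$ be odd and let $k_0\ge0$ be even. There are a constant $C$ and an infinite sequence of integers $j$, with bounded gaps, such that the newforms of weight $k=2^j-k_0$ and level $8N$, with character defined modulo $N$, form at most $C\log k$ Galois orbits. In fact their Hecke fields, one for each orbit, have at most $C\log k$ primes above $2$ in total.
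\end{theorem}

Consequently, in these weights at most $Cd\log k$ newforms have a Hecke field of degree at most $d$, and all but a proportion $\epsilon$ of the newforms have degree $\gg\epsilon k/\log k$. There is no hypothesis on $N$ or on the residual representations. We do not remove the logarithm, and we prove nothing about other weights or about Galois groups.

\subsection{The method}
For these forms $a_2=0$, and its role is taken by the position of the Hodge filtration. We find that position as a zero of the determinant of a pencil of linear maps, obtained by integrating modular forms over certain discs in the supersingular locus. The pencil is close to a pencil of Hankel matrices. We show that it is controlled, for all $j$ at once, by a single finite matrix of analytic functions in four variables, and that passing from $j+1$ to $j$ is an analytic map in these variables. Two finiteness arguments then show that the zeros lie in boundedly many residue discs, and that the sum of their slopes, measured from suitable centres, is $O(j)$.

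Several ingredients are borrowed. The discs carry the supersingular elliptic curves that occur in the stable reduction of the Lubin--Tate tower for $p=2$ (see~\cite{IT}), and reading the Hodge filtration from such pieces follows Coleman and Iovita~\cite{CI}. The cohomology and its Frobenius structure are Dwork's~\cite{Dwo}. The matrix that encodes orthogonal polynomials is due to Fokas, Its, and Kitaev~\cite{FIK}, and its differential equation is the one associated with Painlev\'e~II. The gluing in lemma~\ref{matrix} is modelled on~\cite{SW}.

\section{Counting Galois orbits by computing a pencil}

We normalize $v(2)=1$ and $|\cdot|=2^{-v}$. Let $K$ be a finite extension of $\QQ_2$ containing $\sqrt2$ and a primitive cube root of unity $\zeta_3$. We enlarge it finitely many times, independently of the weight. Let $\rho\in|K^\times|$ be greater than $1$ and sufficiently close to $1$. Let $\C$ be the Banach algebra of Laurent series converging on $|x|=\rho$. We write $\C=\C_+\oplus\C_-$ and $g=[g]_++[g]_-$ for the decomposition into non-negative and negative powers of $x$, and $\Pol_n$ for the polynomials of degree less than $n$. The same symbols are used after extending scalars. The letter $C$ denotes constants independent of the weight. Put
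\[\phi=x^3+\sqrt2\,x,\qquad \nabla=\tfrac{d}{dx}+2\phi'.\]

Replace $N$ by an odd multiple that is at least $5$. Let $X$ be the modular curve of level $\Gamma=\Gamma_0(2)\cap\Gamma_1(N)$. The map $\mat ab{2c}d\mapsto(b,c)\bmod2$ is a homomorphism on $\Gamma$, and its kernel is conjugate to $\Gamma_0(8)\cap\Gamma_1(N)$. For even $k$ let $S_k$ be the space of cusp forms of weight $k$ on $\Gamma$ with character $(-1)^{b+c}$. The operators $T_\ell$ with $\ell\nmid2N$ act semisimply on it.

If $f$ is a newform of level $8M$ with $M\mid N$ and with character defined modulo $M$, then $f(\tau/2)\in S_k$. Indeed, $f$ and its Fricke transform have no even Fourier coefficients, so $\mat1101$ and $\mat10{2M}1$ both act on $f(\tau/2)$ by $-1$. In particular $\delta=\eta(\tau)^4\eta(2\tau)^4\in S_4$, and hence
\[S_k=\delta\cdot H^0(X,\mathscr N_k),\]
where $\mathscr N_k$ is $\omega^{k-4}$ twisted by a fixed cuspidal divisor. We take coefficients in $K$, and we write $S_k=\bigoplus_\alpha S_\alpha$ for the decomposition along the maximal ideals $\alpha$ of the $K$-algebra generated by the $T_\ell$. By strong multiplicity one, theorem~\ref{main} follows from the next theorem.

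\begin{theorem}\label{main2}
There is an infinite sequence of integers $j$, with bounded gaps, for which $S_{2^j-k_0}$ has at most $Cj$ summands $S_\alpha$.
\end{theorem}

Away from the cusps we view forms of weight $k$ as $\frac k2$-fold differentials.

\begin{lemma}\label{discs}
There are disjoint discs $D_1,\dots,D_m\subset X$, away from the cusps, each given by $|x|\le\rho$ in a coordinate $x$ on a larger disc, with the following properties.
\begin{enumerate}
\item Each branch of the correspondence $T_\ell$ maps $D_s$ onto some $D_{s'}$ by a M\"obius transformation $\gamma$ with $v(\gamma x-x)\ge\frac13$.
\item On $D_s$ the form $\delta^2$ is a constant times $g_s^2e^{4\phi}(dx)^4$, with $g_s\in\C_+^\times$.
\item There is a modular form $\Theta$ of weight $4$ on $X$ which has four zeros in the part $|x|\le1$ of each $D_s$, and no other zeros.
\end{enumerate}
\end{lemma}

\begin{proof}
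Let $E_0$ be the supersingular elliptic curve in characteristic $2$. Then $\mathrm{Aut}(E_0)/\pm1\cong A_4$ and $\mathscr O=\mathrm{End}(E_0)\otimes\ZZ_2=\ZZ_2[\zeta_3]\oplus\ZZ_2[\zeta_3]\Pi$, where $\zeta_3\in\mathrm{Aut}(E_0)$ and $\Pi^2=2$. By Serre--Tate theory each supersingular residue disc of $X_1(N)$ is a copy of the Lubin--Tate disc, and each branch of $T_\ell$ is given by an element of $\mathscr O^\times$.

We use the following facts from~\cite[\S\S23, 25]{GH}. The Lubin--Tate disc has a coordinate $u_1$ that lifts the Hasse invariant. It has a period map $w$ to $\mathbb P^1$ which is equivariant when $\mathscr O^\times$ acts on $\mathbb P^1$ through the matrices $\mat{\alpha}{2\bar\beta}{\beta}{\bar\alpha}$ with $\alpha\in\ZZ_2[\zeta_3]^\times$ and $\beta\in\ZZ_2[\zeta_3]$. Explicitly $w=\lim q_i/p_i$, where
\[p_0=1,\quad q_0=u_1,\quad p_i=p_{i-1}+\tfrac12u_1^{2^{2i-1}}q_{i-1},\quad q_i=q_{i-1}+u_1^{2^{2i}}p_i.\]
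Thus $w$ is a coordinate on the disc $v(u_1)>\frac13$, and $v(w)=v(u_1)$ there. The canonical subgroup embeds the annulus $\frac13<v(w)<\frac23$ in $X$.

If $\iota\in\mathrm{Aut}(E_0)$ has order $4$ then $\iota-1$ is a uniformizer, so $v(\iota(0))=1$. Put $y=\sqrt2\,w/\iota(0)$. Like the period map, this coordinate is defined over a finite extension of $\QQ_2$. The annulus is $-\frac16<v(y)<\frac16$, and $1+\Pi\mathscr O$ moves each point of $|y|=1$ by at most $|\sqrt2|$. The involution $\iota$ exchanges $0$ with $\sqrt2$ and $\zeta_3\sqrt2$ with $\zeta_3^2\sqrt2$, so it is $y\mapsto(\sqrt2-y)/(1+\sqrt2y)$. Therefore the quotient map by $A_4$ is
\[\Xi=\bigl(y(y^3-2\sqrt2)/(1+2\sqrt2y^3)\bigr)^3,\]
and the quotient of the annulus is $-2<v(\Xi)<2$.

Let $u=\eta(\tau)^{24}/\eta(2\tau)^{24}$ and $\varepsilon=\eta(2\tau)^{16}/\eta(\tau)^8$, so that $\delta^2=\varepsilon^2u$. The Hauptmodul $u$ is invertible and injective on the quotient annulus. Its valuation is not constant, because the $j$-invariant $(u+256)^3/u^2$ has valuation $12v(u_1)\in(4,8)$. Hence $u$ is a constant times $\Xi^{\pm1}(1+\sum_{i\ne0}c_i\Xi^i)$ with $v(c_i)\ge2|i|$. A function $1+4g$ with $\|g\|<1$ is a square. So on any closed disc of radius less than $1$ inside $|y|=1$, the function $u$ agrees, up to a constant and the square of a unit, with
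\[R=(1-2\sqrt2y^{-3})(1+2\sqrt2y^3)=-7+2\sqrt2(y^3-y^{-3}).\]

Let $r_i$ be the Taylor coefficients of $R$ at a unit $y_0$. Then $r_0$ is a unit, $r_1=6\sqrt2y_0^{-4}(y_0^6+1)$, $v(r_2)=v(r_3)=\frac32$, and $v(r_i)\ge\frac32$ for $i\ge4$. After division by $8$ the equation $r_1^2=4r_0r_2$ reduces to $(y_0^6+1)^2=0$, so we can choose $y_0$ satisfying it. Choose $\varrho$ with $\varrho^3=4r_0/r_3$, so that $v(\varrho)=\frac16$. Then
\[R(y_0+\varrho x)/r_0=(1+ax)^2+4x^3+\cdots,\]
where $v(a)=\frac{11}{12}$ and the omitted coefficients have valuation greater than $2$. The quotient of this by $(1+ax)^2e^{4\phi}$ has the form $1+4g$ with $\|g\|<1$ on $|x|\le\rho$, so it is a square.

In each annulus we take the three discs with coordinates given by $y=\zeta_3^i(y_0+\varrho x)$. We have just shown~(2), and (1) holds because $\frac12-\frac16=\frac13$. For~(3) take $\Theta=\varepsilon\cdot(u-u(y_0))$, whose zeros are the $A_4$-orbits of $y_0$ in the annuli.
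\end{proof}

Let $\mathscr H$ be the two-dimensional space of series $h\in x^{-1}K[[x^{-1}]]$ such that $h'-2\phi'h$ is a polynomial. Lemma~\ref{moments} below shows that they converge for $|x|>1$. The functional $g\mapsto\operatorname{Res}(gh)$ on $\C_+$ kills $\nabla\C_+$, where $\operatorname{Res}$ is the coefficient of $x^{-1}$. For $f\in S_k$ define $f_s\in\C_+$ by $g_sf/\delta=f_s(dx)^{k/2-2}$ on $D_s$. Our pencil is
\[I_h\colon S_k\to(\Pol_{k-1}^*)^m,\qquad I_h(f)=\bigl(P\mapsto\operatorname{Res}(f_sPh)\bigr)_s\qquad(h\in\mathscr H).\]

\begin{lemma}\label{blocks}
The subspaces $V_\alpha=\sum_hI_h(S_\alpha)$ are linearly independent.
\end{lemma}

\begin{proof}
By lemma~\ref{discs}, $(T_\ell f)_s$ is a linear combination, with constant coefficients independent of $f$, of the functions
\[f_{s'}(\gamma x)\,\gamma'(x)^{k/2}\,e^{2\phi(\gamma x)-2\phi(x)}.\]
(The ratio $\gamma^*\delta/\delta$ is determined by its square up to a sign, which is constant on a connected component of the double cover defined by $\delta$.) For $g\in\C_+$ the series $\sum_it^i\nabla^ig/i!=g(x+t)e^{2\phi(x+t)-2\phi(x)}$ converges for $|t|<\rho^{-2}$. As $|\gamma x-x|<\rho^{-2}$, we get
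\[g(\gamma x)\gamma'(x)e^{2\phi(\gamma x)-2\phi(x)}-g=\nabla\sum_{i\ge1}\frac{(\gamma x-x)^i}{i!}\nabla^{i-1}g.\]
Every $P\in\Pol_{k-1}$ equals $\tilde P(\gamma x)\gamma'(x)^{1-k/2}$ for a unique $\tilde P\in\Pol_{k-1}$. Taking $g=f_{s'}\tilde P$, we find that $I_hT_\ell=T_\ell'I_h$ for an operator $T'_\ell$ over $\mathbb C_2$ that does not depend on $h$. The same then holds for the projector onto $S_\alpha$, which is a polynomial in the $T_\ell$. The resulting operator is the identity on $V_\alpha$ and kills the other subspaces.
\end{proof}

Let us call $\alpha$ \emph{regular} if $I_h\colon S_\alpha\to V_\alpha$ is bijective for generic $h$. In that case its determinant $\Delta_\alpha$ is a non-zero homogeneous polynomial on $\mathscr H$, defined over $K$, of degree $\dim S_\alpha\ge1$. We will count the summands by locating the zeros of these polynomials.

\section{Combinatorics}

From now on $n=2^j$ and $k=n-k_0$, and $j$ is sufficiently large. By Dwork's estimate~\cite[\S4]{Dwo}, the series $F_0=\exp(2x^3-2x^6)$ is a unit of $\C_+$. Hence so is $F=\exp(2\phi(x)-2\phi(x^2))$.

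\begin{lemma}\label{moments}
There are linear isomorphisms $h_j\colon K^2\to\mathscr H$ such that the coefficients of $h_j(\lambda_0,\lambda_1)=\sum_{r\ge1}m_rx^{-r}$, viewed as linear forms in $\lambda$, have the following properties.
\begin{enumerate}
\item $|m_r|\le\max\{2,r/n\}$.
\item $2m_{2n}\equiv\lambda_1\bmod2$, and
\[\sum_{r<2n}m_rx^{-r}\equiv\lambda_0x^{-n}+\lambda_1x^{-2n}\Bigl(\sqrt2\,x+\sum_{0\le i<j}x^{3\cdot2^i}\Bigr)\bmod2.\]
\item $h_{j+1}(\lambda)=[F\cdot h_j(\lambda)(x^2)]_-$.
\end{enumerate}
\end{lemma}

\begin{proof}
First replace $\phi$ by $x^3$. The condition on $\sum\mu_rx^{-r}$ becomes $r\mu_r+6\mu_{r+3}=0$ for $r\ge0$. Let $A_n$ be the solution supported on $r\equiv n\bmod3$ with $\mu_n=1$. Then $A_n$ and $A_{2n}$ form a basis of the solutions. Let $s(a)$ be the sum of the binary digits of $a$. For $A_n$ we have
\[\mu_{n-3a}=(-6)^a\Big/\prod_{l=1}^a(n-3l),\qquad\mu_{n+3a}=(-6)^{-a}\prod_{l=0}^{a-1}(n+3l).\]
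Since $v(n\pm3l)=v(l)$ for $0<l<n$, it follows that
\begin{equation}\label{val}
v(\mu_{n-3a})=s(a)\quad(0\le 3a<n),\qquad v(\mu_{n+3a})=j-1-s(a-1)\quad(1\le a\le n).
\end{equation}
For every $a$ the second product has valuation at least $\sum_{1\le i\le j}\lceil a/2^i\rceil+\sum_{i>j}\lfloor a/2^i\rfloor$, and this integer exceeds $a-1-s(\lfloor a/n\rfloor)$. Thus $|\mu_r|\le\max\{1,r/n\}$.

The series $[F_0A_n(x^2)]_-$ is a solution supported on $r\equiv2n\bmod3$, so it is a multiple of $A_{2n}$. Its coefficient of $x^{-2n}$ tends to $1$ as $j\to\infty$, by~\eqref{val} and the overconvergence of $F_0$. So we can multiply the $A_n$ by elements of $\ZZ_2^\times$ to arrange that $A_{2n}=[F_0A_n(x^2)]_-$. Now put
\[h_j(\lambda)=\bigl[e^{2\sqrt2x}\bigl(\lambda_0A_n+\tfrac12\lambda_1A_{2n}\bigr)\bigr]_-.\]
This lies in $\mathscr H$ and satisfies~(3). The coefficient of $x^l$ in $e^{2\sqrt2x}$ has valuation $\frac l2+s(l)\ge\log_2(1+l)$, which gives~(1). It also shows that the terms with $l\ge2$ do not affect $m_r$ modulo $2$ for $r\le2n$. In the range $r<2n$, \eqref{val} gives $A_n\equiv x^{-n}$ and $\frac12A_{2n}\equiv\sum_{i<j}x^{3\cdot2^i-2n}$, and the term $l=1$ contributes $\sqrt2\lambda_1x^{1-2n}$. This proves~(2).
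\end{proof}

\begin{lemma}\label{hankel}
Let $\tau_l=\det(m_{a+b+1})_{0\le a,b<l}$. Then
\[\tau_{n-1}\equiv\lambda_1^{n-1}\quad\text{and}\quad\tau_n\equiv\lambda_0^n+\sqrt2\,\lambda_1^n\quad\bmod2.\]
\end{lemma}

\begin{proof}
The term $\sqrt2\lambda_1$ occurs only in the entry $(n-1,n-1)$. Let $H_j$ be the $n\times n$ matrix over $\mathbb F_2[\lambda]$ obtained by omitting it; this makes sense for all $j\ge0$. Let $H_j'$ be $H_j$ without its last row and column. It is enough to show that $\det H_j=\lambda_0^n$ and $\det H'_j=\lambda_1^{n-1}$, which is clear for $j=0$.

For $j\ge1$ the block of $H_j$ with even row index and odd column index is $H_{j-1}$. The non-zero entries with indices of equal parity are those with $a+b=2n-4$, and they equal $\lambda_1$. In particular the only non-zero diagonal entry is at $(n-2,n-2)$. Both determinants are affine functions of that entry, and alternating matrices of odd size are singular. For $H_j$ the cofactor of the entry therefore vanishes, and once the entry is removed the even--even block is zero. So $\det H_j=(\det H_{j-1})^2$. For $H_j'$ only the cofactor contributes, so $\det H'_j=\lambda_1(\det H'_{j-1})^2$.
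\end{proof}

Let us say that a vector $\lambda$ over a complete extension of $K$ is \emph{$j$-admissible} if $\max|\lambda_i|=1$ and $v(\lambda_0)\notin(0,\frac1n)$. Then $v(\tau_n)\le\frac12$ by lemma~\ref{hankel}, and $\lambda$ is also $(j+1)$-admissible.

\section{Computing the pencil}

Let $\lambda$ be $j$-admissible and let $h=h_j(\lambda)$. Since $\tau_n\ne0$, there are a unique monic polynomial $P$ of degree $n$ and a unique $P^*\in\Pol_n$ such that $[Ph]_-=O(x^{-n-1})$ and $[P^*h]_-=x^{-n}+O(x^{-n-1})$. Put $\sigma=\mat100{-1}$ and
\begin{equation}\label{Y}
Y_j(\lambda)=\begin{pmatrix}P&-[Ph]_+\\P^*&-[P^*h]_+\end{pmatrix}\begin{pmatrix}1&h\\0&1\end{pmatrix}x^{-n\sigma}=1+\sum_{r\ge1}Y^{(r)}x^{-r}.
\end{equation}
Its determinant is a polynomial, hence equal to $1$. By Cramer's rule the coefficients of $P$ and $P^*$ have valuation at least $-\frac32$, so
\begin{equation}\label{bound}
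|Y^{(r)}|\le8(1+r/n).
\end{equation}
Cramer's rule and lemmas~\ref{moments} and~\ref{hankel} also give
\begin{equation}\label{first}
Y^{(1)}_{21}=\tau_{n-1}/\tau_n,\qquad\text{and}\qquad\bigl|2Y^{(1)}_{11}-(\lambda_1/\lambda_0)^n\bigr|<1\ \text{ if }|\lambda_0|=1.
\end{equation}

For $z\in\mathbb A^4$ put $\nu(z)=\frac16(z_1z_4+z_2z_3)$ and consider the equation
\begin{equation}\label{ode}
Y'=A(z)Y-\Bigl(\phi'+\frac{\nu(z)}x\Bigr)Y\sigma,\qquad A(z)=\begin{pmatrix}\phi'-\frac16z_1z_3&z_1x+z_2\\z_3x+z_4&\frac16z_1z_3-\phi'\end{pmatrix}.
\end{equation}
The leading term $3x^2\sigma$ has distinct eigenvalues, and $-\det A(z)=(\phi'+\nu/x)^2+O(1)$. So formal diagonalization at infinity gives a unique solution $Y(z)=1+\sum Y^{(r)}(z)x^{-r}$. Its coefficients are polynomials in $z$, and its determinant is $1$.

\begin{lemma}\label{state}
We have $Y_j(\lambda)=Y(z)$ for a point $z=z_j(\lambda)$ with $\nu(z)=n$. Its coordinates are fixed polynomials in the entries of $Y^{(1)}$ and $Y^{(2)}$, and $z_3=6Y^{(1)}_{21}$.
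\end{lemma}

\begin{proof}
Let $Y=Y_j(\lambda)$ and $A=Y'Y^{-1}+(\phi'+n/x)Y\sigma Y^{-1}$. By~\eqref{Y}, $A$ is obtained from $\mat{\phi'}{h'-2\phi'h}0{-\phi'}$ by a polynomial gauge transformation of determinant $1$. So it is a traceless polynomial matrix, namely $[\phi'Y\sigma Y^{-1}]_+$. As $Y'Y^{-1}=O(x^{-2})$, we have $-\det A=(\phi'+n/x)^2+O(1)$. Comparing coefficients gives the claim.
\end{proof}

We regard the $z_j(\lambda)$ as points of the Berkovich space $\mathbb A^4$ over $K$.

\begin{lemma}\label{conv}
There is an affinoid neighbourhood $\U$ of the closure of the set of all $z_j(\lambda)$, with $j$ large, such that $Y(z)\in\mathrm{SL}_2(\C\,\widehat\otimes\,\mathcal O(\U))$. We may take $|\nu|$ to be as small as we like on $\U$.
\end{lemma}

\begin{proof}
We work first at a radius $\rho_1\in(1,\rho)$. The operators $\frac d{dx}\mp6x^2\colon\C_-\to x^2\C_-$ are bijective. Indeed, the formal inverse sends $x^{-r}$ to
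\[\sum_{a\ge0}\pm6^{-a-1}\prod_{l<a}(r+2+3l)\,x^{-r-2-3a},\]
and the coefficients have absolute value at most $2(a+1)$ because the product lies in $a!\,\ZZ_2$. Given formal bijectivity, bijectivity is equivalent to the induced operator on $\C/\C_+$ being surjective with two-dimensional kernel. Conjugating by $e^{\pm2\sqrt2x}$, we deduce that $\frac d{dx}\mp2\phi'\colon\C_-\to x^2\C_-$ have bounded inverses.

Define $\U$ by a large bound on $|z|$, a small bound on $|\nu|$, and, for $r\le r_0$, the condition that $|Y^{(r)}(z)|$ is at most the least power of $2$ exceeding $8(1+r)$. By~\eqref{bound} this is a neighbourhood of the required kind. Let $Z$ be the truncation of $Y(z)$ after $x^{-r_0}$. Its norm is bounded independently of $r_0$. Both $\det Z-1$ and the error made by $Z$ in~\eqref{ode} are $O(x^{1-r_0})$, with coefficients at most $Cr_0^2$. So for large $r_0$ the gauge transformation $Z$ turns $A(z)$ into $(\phi'+\nu/x)\sigma+\epsilon$, where $\epsilon=O(x^{-2})$ has arbitrarily small norm. The Riccati equation
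\[p'-2\phi'p=\epsilon_{12}+(2\nu/x+\epsilon_{11}-\epsilon_{22})p-\epsilon_{21}p^2\]
then has a small solution $p\in\C_-$ by the contraction principle, and so does its counterpart for the other off-diagonal entry. This diagonalizes the system, leaving $(\phi'+\nu/x)\sigma$ plus a small diagonal term that is $O(x^{-2})$. The antiderivative of that term is small on $|x|\ge\rho$, so its exponential converges there. We obtain a convergent solution of~\eqref{ode} with constant term $1$, and it equals $Y(z)$ by uniqueness.
\end{proof}

We will use the following standard reduction twice. Suppose that an operator over $\mathcal O(\U)$ is, up to composition with an automorphism, the sum of a compact operator and a Fredholm operator defined over $K$. Approximate the compact part by an operator of finite rank. The source and target then split into finite free modules and complements, in such a way that the block between the complements is invertible. Eliminating that block leaves a finite matrix that has the same kernel and cokernel as the operator, after any base change. Note also that for $f\in\C\,\widehat\otimes\,\mathcal O(\U)$ the operator $g\mapsto[fg]_-$ on $\C_+$ is compact, since it has finite rank when $f$ is a Laurent polynomial.

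\begin{lemma}\label{frob}
\begin{enumerate}
\item There is an analytic map $\Psi$ such that $\Psi(z_{j+1}(\lambda))=z_j(\lambda)$ for all large $j$ and all $j$-admissible $\lambda$. It is defined on a neighbourhood of the closure of the set of these $z_{j+1}(\lambda)$.
\item If $\lambda$ is a fixed vector of norm $1$ over a finite extension of $K$, then the sequence $z_j(\lambda)$ is eventually periodic modulo every power of $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E_i$ be the diagonal matrix with entries $1$ and $\prod_{l<i}F(x^{2^l})$, and let $\rho_i=\rho^{1/2^{i-1}}$. By~\eqref{Y} and lemma~\ref{moments}(3),
\begin{equation}\label{B}
Y_{j+i}(x)=B_{j,i}(x)\,Y_j(x^{2^i})\,E_i(x),
\end{equation}
where $B_{j,i}$ is analytic and invertible on $|x|\le\rho_i$. On the circle $|x|=\rho_i$ the other three matrices and their inverses are bounded independently of $i$, $j$, and $\lambda$. For $Y_{j+i}$ this uses the denominator $n$ in~\eqref{bound}. So the $B_{j,i}^{\pm1}$ are uniformly bounded there as well.

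(1) Consider the operator $\mathscr T\colon\xi\mapsto[\xi E_1Y(z)^{-1}]_-$ on $M_2(\C_-)$ over $\mathcal O(\U)$. It differs by a compact operator from the automorphism $\xi\mapsto[\xi E_1]_-Y(z)^{-1}$. At $z=z_{j+1}(\lambda)$ we have $E_1Y(z)^{-1}=Y_j(x^2)^{-1}B_{j,1}^{-1}$. The first factor acts invertibly on $M_2(\C_-)$ and the second acts invertibly on $M_2(\C/\C_+)$. So $\mathscr T$ has a uniformly bounded inverse at these points. The determinant of the associated finite matrix is therefore bounded away from zero at them, and $\mathscr T$ is invertible on a neighbourhood of their closure. The solution of $\mathscr T\xi=-[E_1Y(z)^{-1}]_-$ is analytic in $z$, and at $z_{j+1}(\lambda)$ it equals $Y_j(x^2)-1$. We define $\Psi$ by applying the polynomials of lemma~\ref{state} to its coefficients of $x^{-2}$ and $x^{-4}$.

(2) By~\eqref{B},
\[Y_{l+i}Y_{j+i}^{-1}-1=\bigl[B_{l,i}\cdot(Y_lY_j^{-1}-1)(x^{2^i})\cdot B_{j,i}^{-1}\bigr]_-.\]
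The norm of a series in $x^{-1}$ decreases as the radius grows. So estimating on $|x|=\rho_i$ gives $\|Y_{l+i}-Y_{j+i}\|\le C\|Y_l-Y_j\|$ in $M_2(\C)$, for all $i$. By~\eqref{bound} the $Y_j$ lie in a compact set, so the right side is arbitrarily small for suitable $l>j$.
\end{proof}

Let us write $I_j(\lambda)$ for the map $I_{h_j(\lambda)}$ on $S_k$.

\begin{lemma}\label{matrix}
There is a finite matrix $M$ over $\mathcal O(\U)$ with the following property. Let $j$ be large, let $R$ be a reduced affinoid algebra, and let $\lambda\in R^2$ be $j$-admissible at every point. Then the kernel and cokernel of $M(z_j(\lambda))$ are isomorphic over $R$ to those of $I_j(\lambda)$.
\end{lemma}

\begin{proof}
Write $Y(z)=\mat abcd$. For $g\in\C_+$ and $e\in\Pol_{k_0+1}$ define elements of $\C_-$ by
\[\mathscr Kg=a[dg]_--c[bg]_-,\qquad\mathscr K'e=a[ce]_--c[ae]_-.\]
These operators are compact. Let us interpret them at $z=z_j(\lambda)$, where $P=x^na$, $P^*=x^nc$, $[Ph]_-=x^{-n}b$, and $[P^*h]_-=x^{-n}d$. Use the pairing $\operatorname{Res}(fgh)$ to identify $\Pol_n$ with $\Pol_n^*$, and let $\pi\colon\C_+\to\Pol_n$ be the orthogonal projection.

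Since $ad-bc=1$, the element $f=P[dg]_+-P^*[bg]_+$ of $\C_+$ satisfies
\[f=x^n(g-\mathscr Kg),\qquad fh\equiv x^{-n}(d[bg]_--b[dg]_-)=O(x^{-n-1})\bmod\C_+.\]
Thus $x^n\mathscr Kg=\pi(x^ng)$. Similarly $x^n\mathscr K'e=P^*[ae]_+-P[ce]_+$ lies in $\Pol_n$, and its product with $h$ is $x^{-n}e+O(x^{-n-1})$ modulo $\C_+$. So $x^n\mathscr K'$ maps $\Pol_{k_0+1}$ isomorphically onto the kernel of the restriction map $\Pol_n^*\to\Pol_{k-1}^*$.

Let $X^\circ$ be the affinoid obtained from $X$ by removing the open discs $|x|<\rho$, and let $W=\mathscr N_{-k_0}(X^\circ)$. Restricting to the circles $|x|=\rho$, with the trivializations used to define $f_s$, gives a map $r\colon W\to\C^m$. The map $w\mapsto[rw]_-$ computes the \v Cech cohomology of $\mathscr N_{-k_0}$, so it is Fredholm. By lemma~\ref{discs}(3) we have $\mathscr N_k(X^\circ)=\Theta^{n/4}W$, and on the $s$th circle $\Theta$ is a constant times $x^4U_s(dx)^2$ with $\|U_s-1\|<1$. The constants only rescale the components of $I_j(\lambda)$, so we ignore them. As $|\nu|$ is small, $U^{\nu/4}=(U_s^{\nu/4})_s$ is analytic on $\U$ and close to $1$. Define
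\[\mathscr M\colon W\oplus\Pol_{k_0+1}^m\to\C_-^m,\qquad\mathscr M(w,e)=[U^{\nu/4}rw]_-+\mathscr K[U^{\nu/4}rw]_++\mathscr K'e.\]
Up to a compact operator this is $w\mapsto[rw]_-$ followed by the automorphism $\xi\mapsto[U^{\nu/4}\xi]_-$. Let $M$ be the associated finite matrix.

At $z=z_j(\lambda)$ the operators $\mathscr K$ and $\mathscr K'$ take values in $x^{-n}\Pol_n$. So the composite of $\mathscr M$ with the projection to $(\C/x^{-n}\C_+)^m$ is the \v Cech differential for $\mathscr N_k$ on $W$, and is zero on $\Pol_{k_0+1}^m$. For large $k$ this differential is surjective with kernel $S_k$. Hence $\mathscr M$ has the same kernel and cokernel as the map
\[S_k\oplus\Pol_{k_0+1}^m\to\Pol_n^m,\qquad(f,e)\mapsto(\pi f_s+x^n\mathscr K'e_s)_s.\]
Dividing by $\Pol_{k_0+1}^m$ and its image leaves $I_j(\lambda)$.
\end{proof}

Let $\Delta_j(\lambda)$ be the product of the $\Delta_\alpha(h_j(\lambda))$ over the regular $\alpha$. Let $r_j$ be the rank of $M(z_j(\lambda))$ at those admissible $\lambda$ where $I_j(\lambda)$ has its generic rank. Lemmas~\ref{blocks} and~\ref{matrix} have two consequences.
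\begin{itemize}
\item[(a)] The number of $\alpha$ that are not regular is bounded. Indeed, each of them contributes to the generic kernel or cokernel of $I_j$.
\item[(b)] In the setting of lemma~\ref{matrix}, $\Delta_j(\lambda)$ divides every $r_j\times r_j$ minor of $M(z_j(\lambda))$ in $R$. Indeed, $I_j$ is block diagonal, so $\Delta_j$ divides its minors of size equal to its generic rank. The two families of minors generate the same Fitting ideal of the common cokernel.
\end{itemize}

\section{Proof of theorem~\ref{main2}}

We deduce the theorem from two propositions.

\begin{proposition}\label{classes}
The number of points of $\mathbb P^1(\overline{\mathbb F}_2)$ that are reductions of zeros of $\Delta_j$ is bounded independently of $j$.
\end{proposition}

\begin{proposition}\label{decay}
Let $L$ be a finite extension of $\QQ_2$ and let $(\mathbf z_j)$ be a sequence in $L^d$ that is eventually periodic modulo every power of $2$. Let $\Psi$ and $G$ be locally analytic near its closure, with values in $L^d$ and $L$. Suppose that $\Psi(\mathbf z_{j+1})=\mathbf z_j$ for all $j$, and that $G(\mathbf z_j)\ne0$ for infinitely many $j$. Then $v(G(\mathbf z_j))\le Cj$ along an infinite sequence of $j$ with bounded gaps.
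\end{proposition}

\begin{proof}[Proof that propositions~\ref{classes} and~\ref{decay} imply theorem~\ref{main2}]
The residue field of $K$ is finite and $\Delta_j$ is defined over $K$. So by proposition~\ref{classes} there is a finite unramified extension $L/K$ such that all zeros of all $\Delta_j$ reduce to points defined over the residue field of $L$. Let $e$ be the ramification index of $L$ over $\QQ_2$. For each of the finitely many points $p$ of $\mathbb P^1$ over that residue field, choose a lift $\lambda_p\in L^2$ of norm $1$ at which every $I_j$ has its generic rank. This excludes only countably many lines.

Let $r$ be the largest value that $r_j$ takes infinitely often. By the pigeonhole principle there are $r\times r$ minors $G_p$ of $M$ such that $\prod_pG_p(z_j(\lambda_p))\ne0$ for infinitely many $j$. By lemma~\ref{frob} we can apply proposition~\ref{decay} to $\mathbf z_j=(z_j(\lambda_p))_p$ and $G=\prod_pG_p$. The $G_p$ are bounded on $\U$, so we get a sequence of $j$ with bounded gaps along which
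\[v\bigl(G_p(z_j(\lambda_p))\bigr)\le Cj\quad\text{for all }p.\]
Fix a large $j$ in this sequence. Then $r_j=r$.

Complete $\lambda_p$ to a basis $\lambda_p,\lambda_p'$ of $\mathcal O_L^2$. The residue disc of $p$ consists of the vectors $\lambda=\lambda_p+t\lambda_p'$ with $v(t)>0$, and these are $j$-admissible when $v(t)\ge\frac1n$. On that closed disc $G_p(z_j(\lambda))$ is analytic, bounded by a constant, and divisible by $\Delta_j$, by~(b). Its Newton polygon therefore gives
\begin{equation}\label{jensen}
\sum_p\sum_t\max\{0,v(t)-\tfrac1n\}\le Cj,
\end{equation}
where $t$ runs over the zeros of $\Delta_j$ in the residue disc of $p$, with multiplicity.

Let $\alpha$ be regular with $\dim S_\alpha\le n/2e$. Then $\Delta_\alpha$ has a zero in one of the residue discs. The valuations of its zeros in that disc add up to a positive multiple of $1/e$. So $\alpha$ contributes at least $1/e-1/2e$ to~\eqref{jensen}, and there are at most $Cj$ such $\alpha$. The number of remaining $\alpha$ is bounded, by~(a) and because $\dim S_k\le Cn$.
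\end{proof}

\begin{proof}[Proof of proposition~\ref{classes}]
Let $\kappa$ be the residue field of $K$. We use the following form of Abhyankar's inequality. If $\zeta$ is a point of a $K$-affinoid of dimension $d$, then the residue field $\widetilde{\mathcal H}(\zeta)$ of the valued field $\mathcal H(\zeta)$ has transcendence degree at most $d$ over $\kappa$, and in the case of equality it is finitely generated. By Noether normalization this reduces to~\cite[VI, \S10.3]{Bou}.

It is enough to consider the zeros $(1:t)$ with $|t|=1$. Suppose that the number of their reductions tends to infinity along a set of $j$, and fix a non-principal ultrafilter on that set. We say ``almost all $j$'' in the sense of this ultrafilter. Let $R=K\langle t,t^{-1}\rangle$. By lemma~\ref{hankel}, $\theta_j=\tau_{n-1}(1,t)/\tau_n(1,t)$ is a unit of $R$ of constant absolute value $1$. Put $\lambda^{(j)}=(\theta_j,\theta_jt)$. The function $\tau_{n-1}/\tau_n$ is homogeneous of degree $-1$, so by~\eqref{first} the point $z_j(\lambda^{(j)})$ lies in the hyperplane $z_3=6$. This hyperplane is an affine space $\mathbb A^3$ with coordinates $z_1,z_4,\nu$. Let $\zeta_j$ be the image in it of the Gauss point of $R$, and let $\zeta=\lim\zeta_j$. As $\nu(\zeta_j)=2^j$, the point $\zeta$ lies in the plane $\nu=0$.

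A function analytic near $\zeta$ can be evaluated at $\zeta_j$ for almost all $j$, giving an element of the completion of $K(t)$ for the Gauss norm. These norms lie in the discrete set $|K|$. So reduction defines an embedding of $\widetilde{\mathcal H}(\zeta)$ in the ultrapower of $\kappa(t)$. By~\eqref{first} and lemma~\ref{frob}(1), the function $2Y^{(1)}_{11}\circ\Psi^i$ is analytic near $\zeta$ and has image $(t^{2^{j-i}})_j$. Thus $\widetilde{\mathcal H}(\zeta)$ contains the transcendental element $\Lambda=(t^{2^j})_j$ together with all its $2$-power roots, and it is not finitely generated. By Abhyankar's inequality, $\widetilde{\mathcal H}(\zeta)$ is algebraic over $\kappa(\Lambda)$, and $\zeta$ does not lie on any analytic curve.

Choose a minor $G$ of $M$ which, for almost all $j$, has size $r_j$ and is non-zero at $\zeta_j$. Its germ in the local ring of $\mathbb A^3$ at $\zeta$ is non-zero. That ring is noetherian~\cite[\S2.1]{Ber}, so $G=\nu^aG_1$ with $G_1$ not divisible by $\nu$. We have $G_1(\zeta)\ne0$, since otherwise $\zeta$ would lie on the curve $\nu=G_1=0$. Scale $G_1$ so that $|G_1(\zeta)|=1$, and let $(\bar g_j)_j$ be its reduction. Up to a constant, $\bar g_j$ is the reduction of $G(z_j(\lambda^{(j)}))\in R$ scaled to have norm $1$. By~(b) it vanishes at the reductions of the zeros under consideration.

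As $(\bar g_j)_j$ is algebraic over $\kappa(\Lambda)$, there is a fixed non-zero polynomial $\Phi$ over $\kappa$ with $\Phi(t^n,\bar g_j)=0$ for almost all $j$. This shows that $\bar g_j$ has degree at most $Cn$ as a rational function of $t$. It also shows that $\bar g_j$ has bounded degree over $\kappa(t^n)$. The extension $\kappa(t)/\kappa(t^n)$ is purely inseparable, so $\bar g_j\in\kappa(t^{n/2^c})$ for a fixed $c$. Hence $\bar g_j$ has boundedly many distinct zeros, which is a contradiction.
\end{proof}

\begin{proof}[Proof of proposition~\ref{decay}]
Let $\Sigma$ be the set of accumulation points of the sequence. It is compact, non-empty, and stable under $\Psi$. Put $G_i=G\circ\Psi^i$. For $z\in\Sigma$ let $\mathfrak a_z$ be the ideal generated by all the $G_i$ in the noetherian ring $\mathcal O_z$ of convergent power series at $z$. We use two standard properties of Hilbert--Samuel functions, ordered pointwise (see~\cite{Ben} and~\cite[\S5.2]{BM}). For an ideal generated by finitely many analytic functions, the Hilbert--Samuel function of the quotient is upper semicontinuous in the point. In a fixed number of variables there is no infinite strictly decreasing sequence of such functions.

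Choose $z_0\in\Sigma$ such that the Hilbert--Samuel function of $\mathcal O_{z_0}/\mathfrak a_{z_0}$ is minimal, and choose $s_0$ such that the $G_i$ with $i<s_0$ generate $\mathfrak a_{z_0}$. For $z\in\Sigma$ in a small ball around $z_0$, the Hilbert--Samuel functions of
\[\mathcal O_z/\mathfrak a_z,\qquad\mathcal O_z/(G_i)_{i<s_0},\qquad\mathcal O_{z_0}/\mathfrak a_{z_0}\]
form a non-decreasing chain. By minimality they are equal, so the $G_i$ with $i<s_0$ generate $\mathfrak a_z$.

Let $s_1$ be an eventual period of the sequence modulo the radius of that ball. For every $z\in\Sigma$ there is an $l<s_1$ such that $\Psi^l(z)$ lies in the ball. Put $s=s_0+s_1$. At $\Psi^l(z)$ we have $G_{s-l}\in(G_i)_{i<s_0}$, and composing with $\Psi^l$ gives $G_s\in(G_0,\dots,G_{s-1})$ in $\mathcal O_z$. By the compactness of $\Sigma$ it follows that, for all large $j$,
\[|G(\mathbf z_{j-s})|\le C\max_{0\le i<s}|G(\mathbf z_{j-i})|.\]
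Thus for each large $l$ there is an $l'\in(l,l+s]$ with $|G(\mathbf z_{l'})|\ge|G(\mathbf z_l)|/C$. Starting from a large $l$ with $G(\mathbf z_l)\ne0$ and iterating gives the required sequence.
\end{proof}

\begin{thebibliography}{LTXZ}
\bibitem[Ars]{Ars} B.~Arsovski, \emph{On the reductions of certain two-dimensional crystalline representations, III}, preprint, 2021.
\bibitem[BBL]{BBL} C.~Bao, J.~Bergdall, and B.~Levin, \emph{On the distribution of modular points on deformation spaces}, arXiv:2612.50741.
\bibitem[Ben]{Ben} B.~Bennett, \emph{On the characteristic functions of a local ring}, Ann. of Math. 91 (1970).
\bibitem[Ber]{Ber} V.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).
\bibitem[BPR]{BPR} S.~Bettin, C.~Perret-Gentil, and M.~Radziwi\l\l, \emph{A note on the dimension of the largest simple Hecke submodule}, arXiv:1810.02006.
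\bibitem[BM]{BM} E.~Bierstone and P.~Milman, \emph{Uniformization of analytic spaces}, J. Amer. Math. Soc. 2 (1989).
\bibitem[Bou]{Bou} N.~Bourbaki, \emph{Alg\`ebre commutative}.
\bibitem[CI]{CI} R.~Coleman and A.~Iovita, \emph{Hidden structures on semistable curves}, Ast\'erisque 331 (2010).
\bibitem[DPT]{DPT} L.~Dieulefait, A.~Pacetti, and P.~Tsaknias, \emph{On the number of Galois orbits of newforms}, J. Eur. Math. Soc. 23 (2021).
\bibitem[Dwo]{Dwo} B.~Dwork, \emph{On the zeta function of a hypersurface}, Publ. Math. IH\'ES 12 (1962).
\bibitem[FIK]{FIK} A.~Fokas, A.~Its, and A.~Kitaev, \emph{The isomonodromy approach to matrix models in 2D quantum gravity}, Comm. Math. Phys. 147 (1992).
\bibitem[GH]{GH} B.~Gross and M.~Hopkins, \emph{Equivariant vector bundles on the Lubin--Tate moduli space}, Contemp. Math. 158 (1994).
\bibitem[HM]{HM} H.~Hida and Y.~Maeda, \emph{Non-abelian base change for totally real fields}, Pacific J. Math. 181 (1997).
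\bibitem[IT]{IT} N.~Imai and T.~Tsushima, \emph{Stable models of Lubin--Tate curves with level three}, Nagoya Math. J. 225 (2017).
\bibitem[LTXZ]{LTXZ} R.~Liu, N.~X.~Truong, L.~Xiao, and B.~Zhao, \emph{Slopes of modular forms and geometry of eigencurves}, arXiv:2302.07697.
\bibitem[SZ]{SZ} P.~Sarnak and N.~Zubrilina, \emph{Convergence to the Plancherel measure of Hecke eigenvalues}, arXiv:2201.03523.
\bibitem[SW]{SW} G.~Segal and G.~Wilson, \emph{Loop groups and equations of KdV type}, Publ. Math. IH\'ES 61 (1985).
\bibitem[Ser]{Ser} J.-P.~Serre, \emph{R\'epartition asymptotique des valeurs propres de l'op\'erateur de Hecke $T_p$}, J. Amer. Math. Soc. 10 (1997).
\bibitem[Tsa]{Tsa} P.~Tsaknias, \emph{A possible generalization of Maeda's conjecture}, in Computations with Modular Forms, Springer, 2014.
\end{thebibliography}

\end{document}
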